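\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Transcendence of almost all values of iterated integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth affine curve over $\Qb$, and let $F(x,y)$ be a polynomial in
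iterated integrals from $x$ to $y$ of regular differential forms, whose coefficients
are regular functions of $(x,y)$. We prove that either $F$ is a regular function, or
$F(x,y)$ is transcendental for almost all pairs of algebraic points of bounded degree.
Among the $N^2$ pairs of bounded height there are $O(N^{2-\delta})$ exceptions, where
$\delta>0$ is explicit. There is no restriction on the genus of $X$, on the length of
the integrals, or on the degree and height of the algebraic values that are excluded.
We also prove that, for every $k$, the multiple logarithm of weight $k$ is
transcendental at all but $O(H^{k+1-1/k}\log H)$ of the $\asymp H^{k+1}$ rational
points of height at most $H$. The proof reduces the problem to abelian integrals. It
uses the path composition formula, W\"ustholz's analytic subgroup theorem, a uniform
bound on numbers of zeros, and the counting argument of K\H{o}v\'ari, S\'os and Tur\'an.
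\end{abstract}

\section{Introduction}

Iterated integrals, whose general theory is due to Chen~\cite{chen}, extend both
abelian integrals and polylogarithms. We view $\Qb$ as a subfield of $\C$, and fix a
smooth connected curve $X$ over $\Qb$, closed in some affine space. We also fix a
non-empty open set $U\subset X(\C)$ which is connected, simply connected and
semi-algebraic; its role is to select the paths of integration. Given regular $1$-forms
$\omega_1,\ldots,\omega_k$ on $X$, defined over $\Qb$, and $x,y\in U$, we set
$I(x;\emptyset;y)=1$ and
$$
I(x;\omega_1\cdots\omega_k;y)=\int_x^y I(x;\omega_1\cdots\omega_{k-1};t)\,\omega_k(t),
$$
the integral being taken inside $U$. The integer $k$ is called the length.

Length $1$ gives logarithms, elliptic integrals and abelian integrals. On the line
with some points removed, the forms $dt/(t-a_i)$ give the hyperlogarithms, in
particular the multiple logarithm
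\begin{equation}\label{eq:defL}
L_k(a_1,\ldots,a_k)=\int_{0<t_1<\cdots<t_k<1}\frac{dt_1}{t_1-a_1}\cdots\frac{dt_k}{t_k-a_k},
\qquad a_i\notin[0,1].
\end{equation}
If $|a_i|>1$ for all $i$, then
$$
(-1)^kL_k(a_1,\ldots,a_k)
=\sum_{m_1,\ldots,m_k\ge1}\frac{a_1^{-m_1}\cdots a_k^{-m_k}}{m_1(m_1+m_2)\cdots(m_1+\cdots+m_k)}
=\Li_{1,\ldots,1}\Big(\frac{a_2}{a_1},\ldots,\frac{a_k}{a_{k-1}},\frac1{a_k}\Big).
$$

When $x$ and $y$ are algebraic points, iterated integrals are periods in the sense
of~\cite{kz}. Grothendieck's period conjecture predicts that they are transcendental,
unless there is a geometric reason for them to be algebraic. The work done so far on
this problem is of two kinds.

\medskip

Results of the first kind prove transcendence, but they concern length $1$. The
fundamental one is the analytic subgroup theorem, which we shall use in the following
form (see also~\cite[Chapter 6]{hw}).

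\begin{theo}[W\"ustholz~\cite{wust}]\label{theo:wust}
Let $G$ be a connected commutative algebraic group over $\Qb$, and let
$z\in(\Lie G)\otimes\C$ be such that $\exp_G(z)\in G(\Qb)$. Then the smallest
$\Qb$-subspace of $\Lie G$ whose complexification contains $z$ is the Lie algebra of a
connected algebraic subgroup of $G$, defined over $\Qb$.
\end{theo}

It contains Baker's theorem~\cite[Theorem 2.1]{baker}: logarithms of algebraic numbers
that are linearly independent over $\Q$ are linearly independent over $\Qb$. Huber and
W\"ustholz~\cite{hw} have derived from it all the $\Qb$-linear relations between
integrals of length $1$. Nothing similar is available in length $2$, even for products
of two logarithms. Some information can still be drawn from identities. For instance,
the sum of $L_k$ over the $k!$ permutations of its arguments is
$\prod_i\log(1-1/a_i)$, and it follows easily that $L_k$ is transcendental at a
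proportion at least $1/k!$ of the rational points.

\medskip

Results of the second kind hold in any length, and they rely on Pad\'e approximation.
Iterated integrals are $G$-functions of a local parameter, so the theory of
Bombieri~\cite{bombieri} and Andr\'e~\cite{andre} applies when the endpoints are very
close to each other. Explicit linear independence theorems of this type are due to
David, Hirata-Kohno and Kawashima~\cite{dhk} for polylogarithms, and to
Kawashima~\cite{kawa} for multiple polylogarithms. Baldi, Binyamini and
Urbanik~\cite{bbu} have recently excluded relations of bounded degree between periods
at suitable algebraic points of a family. In all these statements the number field, or
the degree of the relations, is fixed before the point is chosen. Hence they do not
prove that any value is transcendental. The same is true of the estimates for algebraic
points on the graph of a transcendental function (see~\cite{wald}), in which the degree
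and the height of the values have to be bounded.

\medskip

We prove here the predicted transcendence at almost all algebraic points, in every
length and on every curve. Let $\calI$ be the $\Qb$-vector space spanned by the
functions
$$
(x,y)\mapsto f(x)\,g(y)\,I(x;\omega_1\cdots\omega_k;y),\qquad f,g\in\Qb[X],\quad k\ge0,
$$
on $U\times U$. It is an algebra, by the shuffle product formula. It contains the ring
$\Qb[X\times X]$ of regular functions, whose values at algebraic points are all
algebraic.

Every $F\in\calI$ is a finite sum $\sum_{i=1}^ru_i(x)v_i(y)$, by the path composition
formula~\eqref{eq:comp} below. We call the least such $r$ the \emph{rank} of $F$. An
iterated integral of length $k$ has rank at most $k+1$. For $d,h\ge1$, let $X(d,h)$ be
the set of points of $X(\Qb)$ whose coordinates generate a field of degree at most $d$,
and whose absolute logarithmic Weil height is at most $h$. This set is finite, and we
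put $U(d,h)=U\cap X(d,h)$.

\begin{theo}\label{theo:main}
Let $F\in\calI\setminus\Qb[X\times X]$ have rank $r$, and let $n,d\ge1$ be integers.
There exist $C,c>0$ with the following property. For any $\Qb$-subspace $V\subset\C$
of dimension at most $n$, any $h\ge1$, and any finite sets $A\subset U$ and
$B\subset U(d,h)$, we have
\begin{equation}\label{eq:main}
\#\{(x,y)\in A\times B:\ F(x,y)\in V\}\le C\big(|B|+h^c\,|A|\,|B|^{1-1/r}\big).
\end{equation}
\end{theo}

The case $V=\Qb$ gives the statement announced in the abstract.

\begin{coro}\label{coro:pairs}
Let $F\in\calI\setminus\Qb[X\times X]$ have rank $r$. Let $d$ be large enough in terms
of $X$, and put $N=|U(d,h)|$. As $h\to\infty$ we have $N\to\infty$, and $F(x,y)$ is
transcendental for all but $O(N^{2-1/r}(\log N)^c)$ of the $N^2$ pairs
$(x,y)\in U(d,h)^2$, for some $c>0$.
\end{coro}

Exceptions do occur: an iterated integral of positive length vanishes at the $N$ pairs
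$(x,x)$. For real hyperlogarithms our estimates are explicit, and uniform with respect
to the poles of the forms. This allows us to fix the endpoints and to move the poles
instead. The height of a point $a=(p_1/q,\ldots,p_k/q)\in\Q^k$, where $q\ge1$ and
$\gcd(p_1,\ldots,p_k,q)=1$, is here $\max(|p_1|,\ldots,|p_k|,q)$. Let $P_k(H)$ be the
set of points of $(\Q\setminus[0,1])^k$ of height at most $H$, so that
$|P_k(H)|\asymp H^{k+1}$.

\begin{theo}\label{theo:mlog}
Let $k,n,H\ge1$ be integers, and let $V\subset\C$ be a $\Qb$-subspace of dimension at
most $n$. Then
$$
\#\{a\in P_k(H):\ L_k(a)\in V\}\le 4k\,3^k\,\big(1+2\log_2(3H)\big)^n\,H^{k+1-1/k}.
$$
In particular, $L_k$ is transcendental at almost all rational points.
\end{theo}

These theorems do not decide the nature of any given value, and the pointwise problem
remains open. Moreover, the two endpoints in Theorem~\ref{theo:main} have to vary. The
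theorem says nothing about the numbers $\Li_k(y)$ or about multiple zeta values, for
which an endpoint is fixed at a pole.

\medskip

Here is the outline of the proof. The functions $y\mapsto F(x,y)$, for $x\in U$, span
a complex vector space of dimension $r$. We show that this space always contains a
function $g$ of length exactly $1$. Therefore, if $x_1,\ldots,x_r$ are in general
position, we have an identity
\begin{equation}\label{eq:idea}
g(y)=c_1F(x_1,y)+\cdots+c_rF(x_r,y).
\end{equation}
We know nothing about the arithmetic nature of the complex numbers $c_i$, but they do
not depend on $y$. If the $r$ numbers $F(x_i,y)$ are algebraic, then $g(y)$ lies in the
fixed space $\Qb c_1+\cdots+\Qb c_r$. By Theorem~\ref{theo:wust}, this happens for very
few $y$. Hence the graph formed by the exceptional pairs $(x,y)$ contains no large
complete bipartite subgraph, and a graph with this property has few edges~\cite{kst}.

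\medskip

The paper is organized as follows. We prove Corollary~\ref{coro:pairs} in
\S\ref{sec:ex}, where we also give examples and two more corollaries. The counting
argument is in \S\ref{sec:crit}, and the properties of iterated integrals that we need
are in \S\ref{sec:iter}. In \S\ref{sec:proof} we deduce Theorem~\ref{theo:main} from a
proposition on abelian integrals, which is proved in \S\ref{sec:abel}. Finally,
\S\ref{sec:real} deals with real hyperlogarithms and contains the proof of
Theorem~\ref{theo:mlog}. It depends only on \S\ref{sec:crit}, on~\eqref{eq:comp} and on
Baker's theorem.

\section{Examples and consequences}\label{sec:ex}

\begin{proof}[Proof of Corollary~\ref{coro:pairs}]
Fix a non-constant $t\in\Qb[X]$. The set $t(U)$ contains a disk. For large $h'$, this
disk contains at least $e^{h'}$ elements of $\Q(i)$ of logarithmic height at most
$h'$. Each of them has a preimage in $U$. The degree of this preimage is bounded in
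terms of $X$ and $t$. Its height is $O(h')$, because any two heights attached to
divisors of positive degree on a curve are comparable. Hence, if $d$ is large enough,
we have $h\ll\log N$ for large $h$. It remains to apply Theorem~\ref{theo:main} with
$V=\Qb$ and $A=B=U(d,h)$.
\end{proof}

By Lemma~\ref{lem:basis} below, the hypothesis $F\notin\Qb[X\times X]$ holds for
$F=I(x;\omega_1\cdots\omega_k;y)$ as soon as $k\ge1$ and none of the forms $\omega_i$
is exact. This covers the following three examples.

\medskip

Let $k\ge2$, $\omega_1=dt/(1-t)$ and $\omega_2=\cdots=\omega_k=dt/t$. We obtain the
numbers
$$
\Li_k(y)-\sum_{j=0}^{k-1}\Li_{k-j}(x)\,\frac{\log(y/x)^j}{j!}.
$$
There are $\asymp H^4$ pairs of rationals $x,y\in(0,1)$ with denominators at most $H$.
By Proposition~\ref{prop:real} below, this number is transcendental for all but
$O(H^{4-2/k}\log H)$ of them.

Let $X$ be an elliptic curve $s^2=4t^3-g_2t-g_3$ with $g_2,g_3\in\Qb$, and let $\wp$,
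$\zeta$, $\sigma$ be its Weierstrass functions. Take $\omega_1=t\,dt/s$ and
$\omega_2=dt/s$, and let $\alpha$, $\beta$ be the elliptic logarithms of $x$, $y$ in a
fixed lift of $U$ to $\C$. Then
$$
(\beta-\alpha)\,\zeta(\alpha)-\log\frac{\sigma(\beta)}{\sigma(\alpha)}
$$
is transcendental for almost all pairs $(x,y)$, in the sense of
Corollary~\ref{coro:pairs}.

Let $a,b,a',b'\in\Q$ be such that none of $a$, $b$, $a+b$, $a'$, $b'$, $a'+b'$ is an
integer. The integral
$$
\int_{x<s<t<y}s^{a-1}(1-s)^{b-1}\,t^{a'-1}(1-t)^{b'-1}\,ds\,dt
$$
is an iterated integral of two non-exact forms on an open subset of a Fermat curve. It
is transcendental for all but $O(H^{10/3}(\log H)^c)$ pairs of rationals $0<x<y<1$
with denominators at most $H$.

\medskip

Since our bounds are uniform with respect to $V$, they also give linear independence.

\begin{coro}\label{coro:indep}
Let $k,n\ge1$. The numbers $1,L_k(a^{(1)}),\ldots,L_k(a^{(n)})$ are linearly
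independent over $\Qb$ for all $(a^{(1)},\ldots,a^{(n)})\in P_k(H)^n$, apart from a
proportion $O(H^{-1/k}(\log H)^n)$.
\end{coro}

\begin{proof}
If they are dependent, then for some $j\le n$ the number $L_k(a^{(j)})$ lies in the
space spanned by $1,L_k(a^{(1)}),\ldots,L_k(a^{(j-1)})$. We fix $j$ and the points
$a^{(i)}$ with $i\ne j$, and apply Theorem~\ref{theo:mlog} to this space.
\end{proof}

Finally, one endpoint can be fixed if we discard finitely many choices. Densities in
the next statement refer to the sets $U(d,h)$ as $h\to\infty$.

\begin{coro}\label{coro:base}
Let $F$ and $d$ be as in Corollary~\ref{coro:pairs}, and let $\varepsilon>0$. For all
but $O(1/\varepsilon)$ points $x\in U$, the set of $y$ such that $F(x,y)$ is
transcendental has upper density at least $1-\varepsilon$.
\end{coro}

\begin{proof}
Let $A$ be a finite set of points $x$ for which the conclusion fails. Take $V=\Qb$ and
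$B=U(d,h)$. For large $h$, the left-hand side of~\eqref{eq:main} is at least
$\varepsilon|A||B|$. We divide by $|B|$ and let $h\to\infty$. Since $h\ll\log|B|$, we
obtain $\varepsilon|A|\le C$.
\end{proof}

\section{A criterion for functions of finite rank}\label{sec:crit}

The next proposition combines~\eqref{eq:idea} with the double counting of
K\H{o}v\'ari, S\'os and Tur\'an~\cite{kst}.

\begin{prop}\label{prop:crit}
Let $A$, $B$ be finite sets and $r,n\ge1$. Consider a function
$$
F(x,y)=u_0(x)+\sum_{i=1}^ru_i(x)v_i(y),\qquad u_i:A\to\C,\quad v_i:B\to\C,
$$
and a $\C$-linear combination $g$ of $v_1,\ldots,v_r$. Let $Z,T\ge0$ be such that:
\begin{itemize}
\item[$(i)$] For any $(\mu_1,\ldots,\mu_r)\in\C^r\setminus\{0\}$, the function
$\sum_{i=1}^r\mu_iu_i$ has at most $Z$ zeros in $A$.
\item[$(ii)$] For any $c_0\in\C$ and any $\Qb$-subspace $V'\subset\C$ of dimension at
most $rn$, there are at most $T$ points $y\in B$ such that $g(y)\in c_0+V'$.
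\end{itemize}
Then for any $\Qb$-subspace $V\subset\C$ of dimension at most $n$, we have
$$
\#\{(x,y)\in A\times B:\ F(x,y)\in V\}\le Z\,|B|+T^{1/r}\,|A|\,|B|^{1-1/r}.
$$
\end{prop}

\begin{proof}
Put $u=(u_1,\ldots,u_r)$. We say that $(x_1,\ldots,x_r)\in A^r$ is \emph{free} if
$u(x_1),\ldots,u(x_r)$ form a basis of $\C^r$. In that case the coefficient vector of
$g$ is equal to $\sum_jc_ju(x_j)$ for some $c_1,\ldots,c_r\in\C$. With
$c_0=-\sum_jc_ju_0(x_j)$, we obtain
\begin{equation}\label{eq:g}
g(y)=c_0+\sum_{j=1}^rc_jF(x_j,y)\qquad\text{for all }y\in B.
\end{equation}
For $y\in B$, let $A_y=\{x\in A:F(x,y)\in V\}$. If $x_1,\ldots,x_r\in A_y$, then
\eqref{eq:g} shows that $g(y)\in c_0+V'$, where $V'=c_1V+\cdots+c_rV$. This space has
dimension at most $rn$ and does not depend on $y$. By $(ii)$, each free tuple lies in
$A_y^r$ for at most $T$ values of $y$.

On the other hand, $(i)$ says that a proper subspace of $\C^r$ contains $u(x)$ for at
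most $Z$ points $x$. Choosing $x_1,\ldots,x_r$ one after the other, we find at least
$\delta_y^r$ free tuples in $A_y^r$, where $\delta_y=\max(0,|A_y|-Z)$. Therefore
$\sum_y\delta_y^r\le T|A|^r$, and H\"older's inequality gives
$$
\sum_{y\in B}|A_y|\le Z|B|+\sum_{y\in B}\delta_y\le Z|B|+|B|^{1-1/r}\,\big(T|A|^r\big)^{1/r}.
$$
This is the required bound.
\end{proof}

\section{Properties of iterated integrals}\label{sec:iter}

\subsection{Setting and statements}

We fix a point $x_0\in U\cap X(\Qb)$. For any word $w=\omega_1\cdots\omega_k$, the
formulas for the composition and the reversal of paths~\cite{chen} read
\begin{equation}\label{eq:comp}
I(x;w;y)=\sum_{w=w'w''}I(x;w';x_0)\,I(x_0;w'';y),
\end{equation}
\begin{equation}\label{eq:rev}
I(x;\omega_1\cdots\omega_k;x_0)=(-1)^kI(x_0;\omega_k\cdots\omega_1;x).
\end{equation}
They hold for any point of $U$ in place of $x_0$.

We also fix regular forms $\eta_1,\ldots,\eta_b$ whose classes are a $\Qb$-basis of
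$H^1_{\rm dR}(X)=\Omega^1(X)/d\,\Qb[X]$. Let $\mathcal W$ be the set of words in
$\eta_1,\ldots,\eta_b$, including the empty word. The first lemma is classical; for its
part $(i)$ we follow the argument of~\cite{ddms}.

\begin{lem}\label{lem:basis}
$(i)$ For any $x\in U$, the functions $y\mapsto I(x;w;y)$, $w\in\mathcal W$, are
linearly independent over $\C(X)$.

$(ii)$ Any $F\in\calI$ is, in a unique way, a finite sum
\begin{equation}\label{eq:normal}
F(x,y)=\sum_{w\in\mathcal W}f_w(x,y)\,I(x;w;y),\qquad f_w\in\Qb[X\times X].
\end{equation}
If $F=I(x;\omega_1\cdots\omega_k;y)$ and no $\omega_i$ is exact, then $f_w\neq0$ for
some $w$ of length $k$.
\end{lem}

The next two lemmas provide the function $g$ and the constant $Z$ of
Proposition~\ref{prop:crit}.

\begin{lem}\label{lem:one}
Let $F\in\calI\setminus\Qb[X\times X]$. The $\C$-vector space spanned by the functions
$F(x,\cdot)$, $x\in U$, contains a function
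\begin{equation}\label{eq:one}
g(y)=f_0(y)+\sum_{j=1}^bf_j(y)\int_{x_0}^y\eta_j,
\end{equation}
where $f_0,\ldots,f_b\in\Qb[X]$ and $f_1,\ldots,f_b$ are not all zero.
\end{lem}

\begin{lem}\label{lem:zeros}
Let $F\in\calI$. There exists $Z$ such that every non-zero function in the $\C$-vector
space spanned by the functions $F(\cdot,y)$, $y\in U$, has at most $Z$ zeros in $U$.
\end{lem}

\subsection{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:basis}]
$(i)$ We order $\mathcal W$ by length, and lexicographically within each length.
Suppose that there is a non-trivial relation $\sum_w\varphi_wI(x;w;\cdot)=0$ with
$\varphi_w\in\C(X)$. We choose one whose largest word $w_0$ is as small as possible,
and normalize it by $\varphi_{w_0}=1$. The word $w_0$ is not empty. Differentiation
gives
$$
\sum_w\Big(d\varphi_w+\sum_{j=1}^b\varphi_{w\eta_j}\eta_j\Big)I(x;w;\cdot)=0.
$$
Only words smaller than $w_0$ occur here. After division by a non-zero rational form,
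the minimality of $w_0$ shows that all the coefficients vanish. For the words $w$ of
the same length as $w_0$, this means that $\varphi_w$ is constant. Writing
$w_0=w'\eta_i$, we then find that $\sum_j\varphi_{w'\eta_j}\eta_j=-d\varphi_{w'}$ is a
non-trivial combination of the $\eta_j$ with constant coefficients. The function
$\varphi_{w'}$ has no pole on $X$, since its differential has none. This contradicts
the choice of the $\eta_j$.

$(ii)$ Uniqueness follows from $(i)$. Let $\calI_k$ be the set of sums~\eqref{eq:normal}
that involve only words of length at most $k$. Let $w\in\mathcal W$ have length $k$,
and let $\omega=d\varphi+\sum_j\gamma_j\eta_j$ be a regular form, with
$\varphi\in\Qb[X]$ and $\gamma_j\in\Qb$. We claim that
\begin{equation}\label{eq:ibp}
\int_x^yI(x;w;t)\,\omega(t)-\sum_{j=1}^b\gamma_jI(x;w\eta_j;y)\in\calI_k.
\end{equation}
If $k=0$, the left-hand side is $\varphi(y)-\varphi(x)$. If $w=w'\eta_i$, integration
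by parts shows that it is equal to
$$
\varphi(y)I(x;w;y)-\int_x^yI(x;w';t)\,\varphi(t)\eta_i(t),
$$
and the last integral belongs to $\calI_k$ by induction. This proves~\eqref{eq:ibp}.

It follows that $F\mapsto\int_x^yF(x,t)\,\omega(t)$ maps $\calI_k$ into $\calI_{k+1}$,
because a factor $f(x)$ comes out of the integral and a factor $f(t)$ can be absorbed
into $\omega$. This gives the existence of~\eqref{eq:normal}. Moreover, if the class of
$\omega_i$ is that of $\sum_j\gamma_{i,j}\eta_j$, then \eqref{eq:ibp} shows by
induction that the coefficient of $\eta_{j_1}\cdots\eta_{j_k}$ in
$I(x;\omega_1\cdots\omega_k;y)$ is $\prod_i\gamma_{i,j_i}$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Let $(e_\nu)$ be a $\Qb$-basis of $\Qb[X]$. In~\eqref{eq:normal} we write
$f_w(x,y)=\sum_\nu e_\nu(x)f_{\nu,w}(y)$ with $f_{\nu,w}\in\Qb[X]$. By~\eqref{eq:comp},
we have a finite sum
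\begin{equation}\label{eq:sep}
F(x,y)=\sum_{\nu,w'}e_\nu(x)I(x;w';x_0)\,g_{\nu,w'}(y),\qquad
g_{\nu,w'}(y)=\sum_{w''}f_{\nu,w'w''}(y)\,I(x_0;w'';y).
\end{equation}
The functions $x\mapsto e_\nu(x)I(x;w';x_0)$ are linearly independent over $\C$,
by~\eqref{eq:rev} and Lemma~\ref{lem:basis}$(i)$. Hence every $g_{\nu,w'}$ is a
$\C$-linear combination of functions $F(x,\cdot)$.

Let $w$ be a word of maximal length such that $f_w\ne0$, and choose $\nu$ such that
$f_{\nu,w}\ne0$. Since $F\notin\Qb[X\times X]$, the word $w$ is not empty, say
$w=w'\eta_i$. By maximality, only words $w''$ of length $0$ or $1$ contribute to
$g_{\nu,w'}$. This function is therefore of the form~\eqref{eq:one}, with
$f_i=f_{\nu,w}\ne0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:zeros}]
We use the structure $\R_{\rm an,exp}$, generated by the real exponential and the
restricted analytic functions. It is o-minimal~\cite{ddm}. In an o-minimal structure a
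discrete definable set is finite, and the finite members of a definable family have
bounded cardinality~\cite[Chapter 3]{dries}. By~\eqref{eq:sep} and~\eqref{eq:rev}, the
functions under consideration lie in the span of finitely many functions
$e_\nu\,I(x_0;w;\cdot)$. They are holomorphic on the connected set $U$, so the non-zero
ones have discrete zero sets. Thus it is enough to prove that $I(x_0;w;\cdot)$ is
definable on $U$.

We cover the smooth compactification of $X(\C)$ by finitely many small disks. Each of
them is given by $|t|<\varepsilon$ in a slightly larger chart, where $t$ is a rational
function which is a local parameter at the center. We may assume that all points of
the chart, except perhaps the center, belong to $X(\C)$. Each punctured disk is the
union of two slit disks. If $D$ is one of these, then $U\cap D$ is semi-algebraic. It
has finitely many connected components, and they are semi-algebraic.

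Consider the polynomials in $\log t$ whose coefficients are holomorphic on the chart,
apart from a possible pole at the center. This class is stable under multiplication by
a regular form followed by integration. By induction on the length of $w$, the function
$I(x_0;w;\cdot)$ coincides with such a polynomial on each component of $U\cap D$. These
polynomials are definable on $D$. As $U$ is covered by finitely many such components
and finitely many points, the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{sec:proof}

The arithmetic part of the proof is the following statement, which will be established
in \S\ref{sec:abel}. It is essential that $C$ and $c$ do not depend on $V$.

\begin{prop}\label{prop:abel}
Let $f_0,\ldots,f_b\in\Qb[X]$, with $f_1,\ldots,f_b$ not all zero, and let $m,d\ge1$.
There exist $C,c>0$ with the following property. For any $\Qb$-subspace $V\subset\C$ of
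dimension at most $m$ and any $h\ge1$, there are at most $Ch^c$ points $y\in X(d,h)$
such that
\begin{equation}\label{eq:abel}
f_0(y)+\sum_{j=1}^bf_j(y)\int_\gamma\eta_j\in V
\end{equation}
for some path $\gamma$ from $x_0$ to $y$ in $X(\C)$.
\end{prop}

Let $F$, $r$, $n$, $d$ be as in Theorem~\ref{theo:main}, and write
$F(x,y)=\sum_{i=1}^ru_i(x)v_i(y)$. Since $r$ is minimal, the $u_i$ are linearly
independent over $\C$, and so are the $v_i$. Hence the $u_i$ form a basis of the span
of the functions $F(\cdot,y)$, and the $v_i$ form a basis of the span of the functions
$F(x,\cdot)$.

We apply Proposition~\ref{prop:crit} with $u_0=0$ and with the function $g$ of
Lemma~\ref{lem:one}. Assumption~$(i)$ holds by Lemma~\ref{lem:zeros}, with a constant
$Z$ that does not depend on $A$. A translate $c_0+V'$ as in assumption~$(ii)$ is
contained in a $\Qb$-subspace of dimension at most $rn+1$. By
Proposition~\ref{prop:abel} with $m=rn+1$, assumption~$(ii)$ holds with $T=Ch^c$. The
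left-hand side of~\eqref{eq:main} is therefore at most
$$
Z|B|+(Ch^c)^{1/r}|A|\,|B|^{1-1/r}.
$$
This proves Theorem~\ref{theo:main}.\qed

\section{Abelian integrals with values in a given vector space}\label{sec:abel}

In this section we prove Proposition~\ref{prop:abel}. Implied constants may depend on
$X$, $x_0$, the $\eta_j$, the $f_j$, $m$ and $d$, but not on $V$ or $h$. Let $S$ be the
set of points $y\in X(d,h)$ that satisfy~\eqref{eq:abel} and are not common zeros of
$f_1,\ldots,f_b$. There are finitely many common zeros, so it is enough to bound $|S|$.
We assume that $S$ is not empty, and for each $y\in S$ we choose a path $\gamma_y$
such that~\eqref{eq:abel} holds.

\subsection{Application of the analytic subgroup theorem}

Let $G$ be the generalized Jacobian of the smooth compactification of $X$, for a
modulus supported at the points at infinity and large enough to bound the poles of the
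$\eta_j$. We use the following facts from~\cite[Chapter V]{serre}. The group $G$ is
connected, commutative and defined over $\Qb$. There is a morphism $\iota:X\to G$ such
that $\iota(x_0)=0$ and $\iota(X)$ generates $G$. Finally $\eta_j=\iota^*\lambda_j$ for
an invariant form $\lambda_j$ on $G$, which we identify with a $\Qb$-linear form on
$\Lie G$.

Let $\mathcal Y$ be the finite set made of $\Gm$ and of one representative of each
isogeny class of simple abelian quotients of $G$. We put $\rho=4(m+1)(\dim G)^2$. All
group laws are written additively.

\begin{lem}\label{lem:ast}
There exist subgroups $\Gamma_Y\subset Y(\Qb)$ of rank at most $\rho$, for
$Y\in\mathcal Y$, with the following property. For any $y\in S$ there are
$Y\in\mathcal Y$ and a non-zero $\chi_y\in\Hom(G,Y)$ such that
$\chi_y(\iota(y))\in\Gamma_Y$.
\end{lem}

\begin{proof}
For $y\in S$, we lift the path $\iota\circ\gamma_y$ to a path in $(\Lie G)\otimes\C$
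starting at $0$, and denote its endpoint by $z_y$. Then $\exp_G(z_y)=\iota(y)$ and
$\lambda_j(z_y)=\int_{\gamma_y}\eta_j$. Put $\lambda_y=\sum_{j=1}^bf_j(y)\lambda_j$.
This form is defined over $\Qb$, and $\iota^*\lambda_y$ is not exact because the
numbers $f_j(y)$, $j\ge1$, are not all zero.

By~\eqref{eq:abel}, all the numbers $\lambda_y(z_y)$ belong to $V+\Qb$. Hence we can
choose $y_1,\ldots,y_s\in S$, with $1\le s\le m+1$, such that every $y\in S$ satisfies
a relation
\begin{equation}\label{eq:rel}
\lambda_y(z_y)=\sum_{i=1}^s\beta_i(y)\,\lambda_{y_i}(z_{y_i}),\qquad\beta_i(y)\in\Qb.
\end{equation}
Let $G'\subset G^s$ be the subgroup attached by Theorem~\ref{theo:wust} to
$(z_{y_1},\ldots,z_{y_s})$. It contains the point $P=(\iota(y_1),\ldots,\iota(y_s))$.
We set
$$
\Gamma_Y=\{\psi(P):\ \psi\in\Hom(G',Y)\}.
$$
The rank of $\Hom(G',\Gm)$ is at most $\dim G'$. If $Y$ is an abelian variety, a
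homomorphism $G'\to Y$ factors through the maximal abelian quotient of $G'$, so that
$\Hom(G',Y)$ has rank at most $4\dim G'\dim Y$. In both cases $\Gamma_Y$ has rank at
most $\rho$.

Now let $y\in S$, and let $G'_y\subset G\times G^s$ be the subgroup attached to
$(z_y,z_{y_1},\ldots,z_{y_s})$. It contains $(\iota(y),P)$. The smallest $\Qb$-subspace
whose complexification contains a given vector is compatible with $\Qb$-linear maps.
Thus the second projection maps $\Lie G'_y$ onto $\Lie G'$, and hence $G'_y$ onto $G'$.
Its kernel is $G_0\times\{0\}$, for some algebraic subgroup $G_0$ of $G$. The first
projection then induces a homomorphism
$$
\psi:G'\to G/G_0\qquad\text{such that}\qquad\psi(P)=\iota(y)\bmod G_0.
$$

By~\eqref{eq:rel}, the linear form
$(\lambda_y,-\beta_1(y)\lambda_{y_1},\ldots,-\beta_s(y)\lambda_{y_s})$ vanishes on
$\Lie G'_y$. Hence $\lambda_y$ vanishes on $\Lie G_0$, and it comes from an invariant
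form on $G/G_0$. If $G/G_0$ were a power of $\Ga$, possibly trivial, this form would be
exact, and so would $\iota^*\lambda_y$. This is not the case. By Chevalley's structure
theorem, either $G/G_0$ has a non-zero abelian quotient, or it is a product of a vector
group and a non-trivial torus. In both cases there is a surjective homomorphism
$\pi:G/G_0\to Y$ with $Y\in\mathcal Y$. Let $\chi_y$ be the composite map
$G\to G/G_0\to Y$. Then $\chi_y(\iota(y))=(\pi\circ\psi)(P)\in\Gamma_Y$.
\end{proof}

\subsection{Relations with small coefficients}

We fix $Y\in\mathcal Y$, and denote by $S_Y$ the set of $y\in S$ for which
Lemma~\ref{lem:ast} holds with this group. We may assume that $S_Y$ is not empty. The
homomorphism $\chi_y$ depends on $y$, and we have no bound for it. We shall replace it
with a small one, by a classical use of the box principle (see Masser~\cite{masser} for
general results of this type). For the properties of heights used below we refer
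to~\cite[Part B]{hs}.

Let $\chi_1,\ldots,\chi_e$ be a $\Z$-basis of $\Hom(G,Y)$, and put
$Q_l=\chi_l\circ\iota:X\to Y$. The points $\chi_y(\iota(y))$, $y\in S_Y$, span a
subspace of $Y(\Qb)\otimes\Q$ of dimension at most $\rho$. We choose
$y'_1,\ldots,y'_\rho\in S_Y$, not necessarily distinct, such that the corresponding
points span this subspace. We put $q=e(\rho+1)$.

\begin{lem}\label{lem:small}
For any $y\in S_Y$ there exist integers $a_l$ and $b_{i,l}$ of size $O(h^q)$, with
$a_1,\ldots,a_e$ not all zero, such that
\begin{equation}\label{eq:small}
\sum_{l=1}^ea_lQ_l(y)+\sum_{i=1}^\rho\sum_{l=1}^eb_{i,l}Q_l(y'_i)=0\qquad\text{in }Y(\Qb).
\end{equation}
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the logarithmic Weil height if $Y=\Gm$. Otherwise, let it be the
square root of the N\'eron--Tate height attached to a symmetric ample line bundle. In
both cases it defines a norm on the $\Q$-vector space $Y(\Qb)\otimes\Q$.

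Denote by $R_1,\ldots,R_q$ the points that occur in~\eqref{eq:small}, with
$R_l=Q_l(y)$ for $l\le e$. By functoriality of heights, $\|R_j\|\le C_1h$ with
$C_1=O(1)$. Let $\K$ be a number field over which $X$, $Y$ and the $Q_l$ are defined.
Every $\Z$-linear combination $R$ of the $R_j$ has degree at most $d^{\rho+1}$ over
$\K$. By Northcott's theorem, $Y$ has only finitely many points of degree at most
$d^{\rho+1}$ over $\K$ and of norm at most $1$. Hence there exist $\varepsilon>0$ and
an integer $e_0\ge1$, independent of $h$, $V$ and $y$, such that
\begin{equation}\label{eq:gap}
\|R\|<\varepsilon\quad\Longrightarrow\quad e_0R=0.
\end{equation}

By the choice of the $y'_i$, and since $\chi_y\ne0$, there is a relation
$\sum_j\xi_jR_j=0$ in $Y(\Qb)\otimes\Q$ with $\xi\in\Q^q$ and
$(\xi_1,\ldots,\xi_e)\ne0$. Among such relations we choose one with minimal support,
and we normalize it by $\max_j|\xi_j|=1$. Let $M=2+\lfloor qC_1h/\varepsilon\rfloor$.
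By Dirichlet's theorem there exist an integer $p$ with $1\le p\le M^q$, and
$\xi'\in\Z^q$, such that $|p\xi_j-\xi'_j|\le1/M$ for all $j$. Since $M\ge2$, the vector
$\xi'$ is non-zero, its support is contained in that of $\xi$, and $|\xi'_j|\le M^q$.
Moreover
$$
\Big\|\sum_j\xi'_jR_j\Big\|=\Big\|\sum_j(\xi'_j-p\xi_j)R_j\Big\|\le\frac{qC_1h}{M}<\varepsilon,
$$
so that $\sum_je_0\xi'_jR_j=0$ in $Y(\Qb)$, by~\eqref{eq:gap}.

Suppose that $\xi'_1=\cdots=\xi'_e=0$. Subtracting a suitable multiple of $\xi'$ from
$\xi$, we would obtain a relation with smaller support and with the same first $e$
coefficients. This contradicts the choice of $\xi$. Hence the coordinates of $e_0\xi'$
have the required properties.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{prop:abel}}

The points $y'_i$ do not depend on $y$. Thus Lemma~\ref{lem:small} gives a list of
$O(h^{q^2})$ equations~\eqref{eq:small} such that each $y\in S_Y$ satisfies one of
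them. The solutions of one equation form a fiber of the morphism
$Q_a=\sum_la_lQ_l:X\to Y$, where $a=(a_1,\ldots,a_e)\ne0$. This morphism is not
constant: indeed $Q_a(x_0)=0$, the set $\iota(X)$ generates $G$, and
$\sum_la_l\chi_l\ne0$.

Put $|a|=\max_l|a_l|$. If $Y=\Gm$, then $Q_a$ is a product of powers of fixed rational
functions, so it has degree $O(|a|)$. If $Y$ is an abelian variety, we embed it in a
projective space by a symmetric very ample line bundle $\mathcal L$, and extend $Q_a$
to the compactification of $X$. By the theorem of the cube, $\deg Q_a^*\mathcal L$ is a
quadratic form in $a$. This degree bounds the cardinality of each fiber, as one sees by
taking a hyperplane that passes through the given point and does not contain $Q_a(X)$.

In both cases each equation has $O(|a|^2)=O(h^{2q})$ solutions, and therefore
$|S_Y|=O(h^{q^2+2q})$. Since $S$ is the union of the finitely many sets $S_Y$, this
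proves Proposition~\ref{prop:abel}.\qed

\section{The case of real hyperlogarithms}\label{sec:real}

On an interval of the real line, Rolle's theorem can be used in place of
Lemma~\ref{lem:zeros}, and Baker's theorem in place of \S\ref{sec:abel}. The constants
are then explicit, and the exponent is better. We write $I(x;a_1,\ldots,a_k;y)$ for the
iterated integral of the forms $dt/(t-a_i)$ along the segment from $x$ to $y$.

\begin{prop}\label{prop:real}
Let $a_1,\ldots,a_k\in\Q$, and let $J\subset\R$ be an open interval that contains none
of them. Let $A\subset J$ and $B\subset J\cap\Q$ be finite sets. Let $M\ge1$ be such
that the numerator and the denominator of $|y-a_k|$ are at most $M$ for all $y\in B$.
Then for any $\Qb$-subspace $V\subset\C$ of dimension at most $n$, we have
$$
\#\{(x,y)\in A\times B:\ I(x;a_1,\ldots,a_k;y)\in V\}
\le(k-1)|B|+(1+2\log_2M)^n\,|A|\,|B|^{1-1/k}.
$$
\end{prop}

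\begin{proof}
Fix $x_0\in J$. By~\eqref{eq:comp}, the function $I(x;a_1,\ldots,a_k;y)$ has the shape
required in Proposition~\ref{prop:crit}, with $r=k$, $u_0(x)=I(x;a_1,\ldots,a_k;x_0)$
and
$$
u_i(x)=I(x;a_1,\ldots,a_{i-1};x_0),\qquad v_i(y)=I(x_0;a_i,\ldots,a_k;y),\qquad1\le i\le k.
$$

Let us prove by induction on $k$ that $\sum_{i=1}^k\mu_iu_i$ has at most $k-1$ zeros
in $J$ if $(\mu_1,\ldots,\mu_k)\ne0$. Taking the real or the imaginary part, we may
assume that the $\mu_i$ are real. If $\mu_i=0$ for all $i\ge2$, the function is a
non-zero constant. Otherwise its derivative is
$$
-\frac1{x-a_1}\sum_{i=2}^k\mu_i\,I(x;a_2,\ldots,a_{i-1};x_0),
$$
which has at most $k-2$ zeros by induction, and we apply Rolle's theorem. Thus
assumption~$(i)$ holds with $Z=k-1$.

We take $g(y)=v_k(y)=\log\frac{y-a_k}{x_0-a_k}$. Let $B'$ be the set of $y\in B$ such
that $g(y)\in c_0+V'$, where $\dim_{\Qb}V'\le kn$. For $y,y'\in B'$, the logarithm of
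the positive rational number $(y-a_k)/(y'-a_k)$ lies in $V'$. By Baker's theorem, these
rational numbers generate a group of rank at most $kn$. Therefore the vectors
$(\operatorname{ord}_p(y-a_k))_{p\text{ prime}}$, for $y\in B'$, lie in an affine
$\Q$-subspace of dimension at most $kn$. A point of this subspace is determined by at
most $kn$ suitably chosen coordinates. For our vectors, each coordinate is an integer
of absolute value at most $\log_2M$. Finally the vector determines $y$, because the
sign of $y-a_k$ is constant on $J$. Hence assumption~$(ii)$ holds with
$T=(1+2\log_2M)^{kn}$, and Proposition~\ref{prop:crit} gives the result.
\end{proof}

\begin{Remark}
Together with~\eqref{eq:g}, this proof gives an analogue of the six exponentials
theorem. Let $x_1,\ldots,x_k\in J$ be distinct, and let
$y_0,\ldots,y_{k+1}\in J\cap\Q$ be such that the $k+1$ numbers $(y_j-a_k)/(y_0-a_k)$,
$j\ge1$, are multiplicatively independent. Then at least one of the numbers
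$I(x_i;a_1,\ldots,a_k;y_j)$ is transcendental.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{theo:mlog}]
Let $E$ be the set of $a\in P_k(H)$ such that $L_k(a)\in V$. Given
$a=(p_1/q,\ldots,p_k/q)\in E$, written in lowest terms, and an integer $x$ with
$1\le x\le H$, we put $b_i=p_i+x$ and $y=q+x$. No $b_i$ lies in $[x,y]$, and the change
of variable $t\mapsto x+qt$ in~\eqref{eq:defL} gives
$$
I(x;b_1,\ldots,b_k;y)=L_k(a)\in V.
$$
We obtain in this way $H|E|$ distinct tuples of integers $(x,b_1,\ldots,b_k,y)$, with
$1\le x,y\le2H$ and $-H<b_i\le2H$.

There are at most $(3H)^k$ choices for $(b_1,\ldots,b_k)$. We fix one of them. The
points $x$ and $y$ lie in the same connected component $J$ of
$\R\setminus\{b_1,\ldots,b_k\}$. For each component we apply
Proposition~\ref{prop:real} with $A=B=J\cap\{1,\ldots,2H\}$ and $M=3H$. The
cardinalities of these sets add up to at most $2H$, and $2-1/k\ge1$. Hence the number
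of pairs $(x,y)$ is at most
$$
2(k-1)H+\big(1+2\log_2(3H)\big)^n(2H)^{2-1/k}\le4k\big(1+2\log_2(3H)\big)^nH^{2-1/k}.
$$
Multiplying by $(3H)^k$ and dividing by $H$, we obtain the stated bound for $|E|$.
\end{proof}

\bigskip

\noindent{\em Key words and phrases.} Iterated integrals, Multiple logarithms, Periods,
Transcendence, Analytic subgroup theorem.

\medskip

\noindent{\em 2020 Mathematics Subject Classification.} Primary 11J81, 11J91,
Secondary 11G55, 11J86, 05C35.

\end{document}
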